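\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\s{\mathbb{S}}
\def\r{\mathbb{R}}
\def\c{\mathbb{C}}
\def\z{\mathbb{Z}}
\def\rp{\mathbb{RP}}
\DeclareMathOperator{\Area}{Area}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Existence of Hamiltonian stationary Lagrangian spheres]{On the existence of Hamiltonian stationary Lagrangian spheres in compact K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact K\"ahler surface whose universal cover is not contractible contains a Hamiltonian stationary Lagrangian sphere, possibly with finitely many branch points and Schoen--Wolfson conical points. If the K\"ahler class vanishes on a spherical class on which $c_1$ does not, there are infinitely many such spheres, none of them minimal. This applies to every simply connected projective surface whose polarization is not proportional to $c_1$. No assumption is made on the curvature or the symmetries of the metric.
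\end{abstract}

\maketitle

\section{Introduction}

Sacks and Uhlenbeck \cite{SaU} proved in 1981 that a closed Riemannian manifold with non-contractible universal cover contains a branched minimal sphere. In a K\"ahler surface $(M,\omega)$ one may ask for a Lagrangian version of their theorem. The critical points to look for are the {\it Hamiltonian stationary} Lagrangian surfaces of Oh \cite{O}, whose area is critical under Hamiltonian deformations. If $H$ is the mean curvature vector and $\alpha_H=H\lrcorner\,\omega$, such a surface $\Sigma$ satisfies
\begin{equation}\label{EL}
d^*\alpha_H=0,\qquad d\alpha_H=\mathrm{Ric}_{|\Sigma}.
\end{equation}
When $M$ is Einstein the form $\alpha_H$ is harmonic, so an immersed Hamiltonian stationary sphere is minimal. Castro, Torralbo and Urbano \cite{CTU} asked what happens for non-Einstein metrics. In the product of two round spheres of different radii they found an explicit non-minimal example, and they showed that it is the only immersed one up to congruence. Their method depends on the curvature of the factors being constant.

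For general metrics, Joyce, Lee and Schoen \cite{JLS} constructed small Hamiltonian stationary tori, but spheres have to be found by global methods. Schoen and Wolfson \cite{SW} minimized area among Lagrangian surfaces in a class $A$ with $\omega(A)=0$. They proved that the minimizers are smooth immersions except at finitely many branch points and {\it conical points}. At a conical point the tangent cone is unitarily equivalent to the cone over a curve
\[
t\mapsto\big(\sqrt{p+1}\,e^{ipt},\ i\sqrt p\,e^{-i(p+1)t}\big),\qquad p\geq1 .
\]
Conical points do occur in minimizers \cite{SW,W}, and all these cones are now known to minimize area among Lagrangian discs \cite{GLO}. Rivi\`ere \cite{R} and Pigati and Rivi\`ere \cite{PR} have developed a min-max theory with the same regularity for Legendrian surfaces in closed Sasakian $5$-manifolds.

Both theories need a rationality property of $\omega$. For a generic symplectic class no non-torsion integral class has $\omega(A)=0$, and there is no circle bundle to lift to. Moreover, neither theory says whether there are infinitely many spheres. Our purpose is to prove existence with no rationality assumption, and to prove that there are infinitely many spheres in the presence of one rational relation of non-Einstein type.

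In this paper a {\it Hamiltonian stationary Lagrangian sphere} is a non-constant, Lipschitz, weakly conformal map $\s^2\to M$ which is a smooth Hamiltonian stationary Lagrangian immersion outside a finite set of branch points and conical points. A {\it minimizer} is a homotopically non-trivial, weakly conformal Lagrangian map from $\s^2$ or $\rp^2$ which has least area among the Lagrangian maps homotopic to it. The complex structure need not be integrable: $M$ will be a closed connected symplectic $4$-manifold with an arbitrary compatible metric.

\begin{theorem}\label{Th1}
If $\pi_2(M)\neq0$, then $M$ contains a Hamiltonian stationary Lagrangian sphere, which is either a minimizer or the double cover of a minimizer $\rp^2\to M$. Moreover, the classes of the minimizers generate $\pi_2(M)\otimes\z_2$ as a $\pi_1(M)$-module.
\end{theorem}

\begin{corollary}\label{Cor1}
Every compact K\"ahler surface with non-contractible universal cover contains a Hamiltonian stationary Lagrangian sphere.
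\end{corollary}

\begin{theorem}\label{Th2}
Suppose that some $A\in\pi_2(M)$ satisfies $\omega(A)=0$ and $c_1(A)\neq0$. Then $M$ contains a sequence of Hamiltonian stationary Lagrangian spheres $u_j$ such that:
\begin{enumerate}
\item each $u_j$ is a minimizer, is not a minimal surface, and is not a multiple cover;
\item the images $u_j(\s^2)$ are pairwise distinct;
\item the area and the number of conical points of $u_j$ tend to infinity.
\end{enumerate}
\end{theorem}

The hypothesis of Theorem \ref{Th2} is cohomological, and it excludes K\"ahler--Einstein metrics in the class $[\omega]$.

\begin{corollary}\label{Cor2}
Let $M$ be a simply connected compact K\"ahler surface.
\begin{enumerate}
\item If $[\omega]$ is rational and $c_1(M)$ is not a real multiple of $[\omega]$, then the conclusion of Theorem \ref{Th2} holds for every K\"ahler metric in $[\omega]$.
\item If $c_1(M)\ne0$ and $h^{1,1}(M)\geq2$, then the same is true for a dense set of K\"ahler classes.
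\end{enumerate}
\end{corollary}

\begin{remark}
{\rm Take the product of two round spheres whose areas are different and commensurable. The uniqueness theorem of \cite{CTU} then fails as soon as conical points are allowed: there are infinitely many non-congruent spheres, and this remains true for every compatible metric.

Singular points cannot be excluded from Theorem \ref{Th1} (see section 4). We do not know whether there are infinitely many spheres when $\omega$ is injective on $\pi_2(M)$.}
\end{remark}

The proofs are given in section 3. The local regularity theory is taken from \cite{SW}, and section 3.1 adapts the compactness argument of \cite{SaU,SW} to our minimization problems.

In section 3.2 we prove Theorem \ref{Th1} by minimizing over {\it projective planes}. Since $H^2(\rp^2;\r)=0$, the symplectic form imposes no condition on their homotopy class, and the double cover of a minimizer is a sphere. Schoen and Wolfson had already observed that every $\z_2$-homology class contains a Lagrangian cycle, and non-orientable competitors were studied by Qiu \cite{Q}.

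In section 3.3 we prove Theorem \ref{Th2}. A minimizer with $c_1\neq0$ has a conical point, and by a theorem of \cite{SW} its double covers are not minimizers. We deduce that a least-area collection of spheres with prescribed total Chern number never contains the same sphere twice. Finitely many minimizers can therefore account for only finitely many Chern numbers.

\section{Preliminaries}

Let $\Sigma$ be $\s^2$ or $\rp^2$ with the round metric, and embed $M$ isometrically in a Euclidean space. For $u\in W^{1,2}(\Sigma,M)$ we write $E(u)=\frac12\int|du|^2$. Then $\Area(u)\leq E(u)$, with equality exactly when $u$ is weakly conformal. We call $u$ {\it Lagrangian} if $u^*\omega=0$ almost everywhere. The weak limit of a sequence of Lagrangian maps with bounded energy is Lagrangian \cite[Proposition 2.6]{SW}; for $\rp^2$, apply this on the double cover. Results of \cite{SW} are numbered as in its arXiv version.

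We recall how a homotopy class is assigned to a $W^{1,2}$ map (\cite{ScU}; see also \cite[Lemma 2.5]{SW}). There is $\varepsilon_0>0$ with the following property. If $u$ has energy at most $\varepsilon_0$ on every disc of radius $r$, then its averages over discs of radius $h\leq r$ stay in a tubular neighbourhood of $M$. Their projections to $M$ are continuous and homotopic to each other, and this is the homotopy class of $u$. It is locally constant in the strong topology, in which smooth maps are dense. Two consequences will be used:
\begin{itemize}
\item[(H1)] a map of sufficiently small energy is null-homotopic;
\item[(H2)] if $u_j\rightharpoonup u$ and the above bound holds for all $u_j$ with the same $r$, then $u_j$ is homotopic to $u$ for large $j$.
\end{itemize}
Indeed, in (H2) the averages at scale $r$ converge uniformly.

Let $\widetilde M$ be the universal cover. We write $\Pi=\pi_2(M)=H_2(\widetilde M;\z)$, so that $H_2(\widetilde M;\z_2)=\Pi/2\Pi$. Let $\mathcal L(\Sigma)$ be the set of Lagrangian $W^{1,2}$ maps $\Sigma\to M$ whose homotopy class lifts to $\widetilde M$. A map $u\in\mathcal L(\Sigma)$ has a class $[u]$, which lies in $\Pi$ if $\Sigma=\s^2$ and in $\Pi/2\Pi$ if $\Sigma=\rp^2$. This class is defined up to the action of $\pi_1(M)$.

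Let $B\subset\Sigma$ be a round disc such that the trace of $u$ on $\partial B$ is in $W^{1,2}(\partial B)$, and let $f\in W^{1,2}(B,M)$ have the same trace. Let $v$ be obtained from $u$ by replacing $u_{|B}$ with $f$, and let $w$ be the sphere formed by $u_{|B}$ and $f$. Then, for suitable lifts,
\begin{equation}\label{add}
[u]=[v]+[w].
\end{equation}
This is clear for continuous maps. In general the three pieces are strong limits of continuous maps with the same trace: insert a thin collar on which the map is radially constant, and average over discs whose radius tends to zero at $\partial B$.

The {\it period} of a short closed curve $\gamma$ is $\int_\gamma\lambda$, where $\lambda$ is a primitive of $\omega$ in a Darboux ball containing $\gamma$.

\begin{lemma}\label{fill}
There are $\delta,C>0$ such that every $\gamma\in W^{1,2}(\s^1,M)$ with length $L\leq\delta$ and zero period bounds a continuous Lagrangian $W^{1,2}$ disc $f$ with
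\[
\operatorname{diam} f\leq CL,\qquad E(f)\leq C\int_{\s^1}|\gamma'|^2 .
\]
\end{lemma}

\begin{proof}
We use the filling theorem of Gromov and Allcock \cite{A} in its Lipschitz form \cite{WY}: an $L$-Lipschitz loop in the $5$-dimensional Heisenberg group extends to a $CL$-Lipschitz map of the disc.

Assume $L>0$ and write $\gamma=\gamma_0\circ s$, where $\gamma_0$ has constant speed and $s'=2\pi|\gamma'|/L$. In a Darboux chart $\gamma_0$ has a closed horizontal lift, because its period vanishes. So it bounds a $CL$-Lipschitz Lagrangian disc, which stays in the chart if $\delta$ is small. Attach to it the annulus
\[
(r,t)\mapsto\gamma_0\big((1-r)t+rs(t)\big),\qquad 0\leq r\leq1 .
\]
This annulus has rank at most one, so it is Lagrangian. Its energy is at most $C(L^2+\int|\gamma'|^2)$, and $L^2\leq2\pi\int|\gamma'|^2$.
\end{proof}

The next lemma follows the proof of \cite[Proposition 2.1]{SW}, and it does not require an orientation.

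\begin{lemma}\label{nonempty}
A smooth map $F:\Sigma\to M$ with $F^*\omega$ exact is homotopic to a Lagrangian $W^{1,2}$ map. In particular, this holds for every smooth map $\rp^2\to M$.
\end{lemma}

\begin{proof}
Write $F^*\omega=d\beta$, and take a triangulation whose triangles have diameter and side lengths at most $h$. For each edge $e$, with a chosen orientation, we have $\int_e\beta=O(h)$. Redefine $F$ on $e$ by appending to $F_{|e}$ a loop of length $O(\sqrt h)$ and period $-\int_e\beta$.

Let $T$ be a triangle, with either orientation. The old image of $\partial T$ has period $\int_TF^*\omega=\int_{\partial T}\beta$, so the new image has period zero. Fill it by Lemma \ref{fill}. The resulting map is continuous, Lagrangian and $O(\sqrt h)$-close to $F$. For small $h$ it is therefore homotopic to $F$.
\end{proof}

We also use the classical fact that, for $u\in\mathcal L(\Sigma)$,
\begin{equation}\label{AE}
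\Area(u)=\inf_\varphi E(u\circ\varphi),
\end{equation}
where $\varphi$ ranges over the diffeomorphisms of $\Sigma$, orientation preserving if $\Sigma=\s^2$. To see this, choose a bounded measurable conformal structure for which the energy of $u$ is close to its area. Approximate it almost everywhere by uniformly bounded smooth structures, and apply dominated convergence and the uniformization theorem.

Finally, we state the results of Schoen and Wolfson that we need.

\begin{theorem}[\cite{SW}]\label{ThSW}
Let $u:\Sigma\to M$ be a minimizer.
\begin{enumerate}
\item The map $u$ is Lipschitz. It is a smooth Hamiltonian stationary Lagrangian immersion outside a finite set of branch points and conical points.
\item If $\Sigma=\s^2$, the local Maslov indices of $u$ add up to a fixed non-zero multiple of $c_1(u)$. They are $0$ at branch points and $\pm1$ at conical points.
\item If $\Sigma=\s^2$ and $u\circ\phi$ is also a minimizer for some holomorphic map $\phi:\s^2\to\s^2$ of degree at least two, then $u$ has no conical points.
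\end{enumerate}
\end{theorem}

Part (1) is Theorems 2.8 and 4.10 of \cite{SW} together with the classification of cones in its section 7. It is a local result about minimizing discs, so it applies equally to $\rp^2$. For (2) see Propositions 2.2, 7.3 and 7.5 of \cite{SW}. Part (3) is Theorem 8.4 of \cite{SW}; the reason behind it is that a multiply covered non-flat cone is unstable.

\section{Proof of the main theorems}

\subsection{Compactness or splitting}

\begin{proposition}\label{split}
Let $u_j\in\mathcal L(\Sigma)$ with $E(u_j)\to a\in(0,\infty)$. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item[(a)] There is $u\in\mathcal L(\Sigma)$, homotopic to every $u_j$, with $E(u)\leq a$.
\item[(b)] There are $v_j\in\mathcal L(\Sigma)$, $w_j\in\mathcal L(\s^2)$ and $\eta\in(0,a]$ such that
\[
[u_j]=[v_j]+[w_j],\qquad E(v_j)\to a-\eta,\qquad E(w_j)\to\eta .
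\]
If $\Sigma=\s^2$, then $\eta\leq a/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mu_j$ be the energy measure of $u_j$. If $\Sigma=\s^2$, we compose $u_j$ with a M\"obius transformation so that $\mu_j$ has its barycentre at the origin of $\r^3$. This is possible by Hersch's lemma, since $\mu_j$ has no atoms. Pass to a subsequence such that $\mu_j\rightharpoonup\mu$ and $u_j\rightharpoonup u$. The measure $\mu$ has mass $a$. If $\Sigma=\s^2$, its barycentre is the origin, so each atom has mass at most $a/2$.

If $\mu$ has no atoms, there is $r>0$ such that every disc of radius $r$ has $\mu_j$-measure at most $\varepsilon_0$ for large $j$. Then (a) follows from (H2), the weak closure of the Lagrangian condition and lower semicontinuity.

Suppose now that $\mu$ has an atom of mass $\eta$, and take a conformal coordinate centred at it. Choose $s_j\to0$ so slowly that both $\mu_j(B_{s_j})$ and $\mu_j(B_{2s_j})$ tend to $\eta$. By Fubini's theorem there are $r_j\in(s_j,2s_j)$ such that the loops $\gamma_j(t)=u_j(r_je^{it})$ satisfy $\int|\gamma_j'|^2\to0$. Their periods $p_j$ tend to zero.

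We claim that $p_j=0$ for large $j$. Close up the restriction of $u_j$ to $B_{r_j}$ with the cone over $\gamma_j$ in a Darboux ball. This gives a sphere of bounded energy and symplectic area $-p_j$. The integral of any fixed closed $2$-form over these spheres is bounded. Hence their classes lie in a finite subset of the integral lattice of $H_2(M;\r)$. So $p_j$ takes finitely many values, which proves the claim. This holds even if the periods of $\omega$ are dense in $\r$.

By Lemma \ref{fill}, $\gamma_j$ bounds a Lagrangian disc $f_j$ with $E(f_j)\to0$. Define $v_j$ and $w_j$ as in \eqref{add}, with $B=B_{r_j}$ and $f=f_j$. The map $v_j$ agrees with $u_j$ outside a disc, so its homotopy class also lifts to $\widetilde M$. By conformal invariance of the energy, (b) holds.
\end{proof}

\subsection{Minimizing projective planes}

Let $V$ be a proper $\pi_1(M)$-invariant subgroup of $\Pi$. Let $\mathcal A_V$ consist of
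\begin{itemize}
\item the maps $u\in\mathcal L(\s^2)$ with $[u]\notin V$, and
\item in case $2\Pi\subset V$, the maps $u\in\mathcal L(\rp^2)$ with $[u]\notin V/2\Pi$.
\end{itemize}

\begin{proposition}\label{exist}
If $\mathcal A_V$ is not empty, it contains a minimizer.
\end{proposition}

\begin{proof}
Let $a$ be the infimum of the area on $\mathcal A_V$. By \eqref{AE} it is also the infimum of the energy, and $a>0$ by (H1). Let $a'\in[a,\infty]$ be the infimum over the spheres in $\mathcal A_V$.

Suppose that $a'=a$, and take spheres $u_j\in\mathcal A_V$ with $E(u_j)\to a$. In case (b) of Proposition \ref{split}, one of $v_j$, $w_j$ belongs to $\mathcal A_V$, since $V$ is a subgroup. But both have energy less than $a$ for large $j$, which is impossible.

Suppose that $a'>a$, and take projective planes $u_j\in\mathcal A_V$ with $E(u_j)\to a$. In case (b) we have $E(w_j)\to\eta\leq a<a'$, so $[w_j]\in V$ for large $j$. Then $v_j\in\mathcal A_V$, while $E(v_j)\to a-\eta<a$. This is again impossible.

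So (a) holds in both situations, and it gives $u\in\mathcal A_V$ with
\[
a\leq\Area(u)\leq E(u)\leq a .
\]
Thus $u$ is weakly conformal. It has least area in $\mathcal A_V$, and $\mathcal A_V$ contains every Lagrangian map homotopic to $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
Let $V\subset\Pi$ be the invariant subgroup containing $2\Pi$ such that $V/2\Pi$ is generated by the classes of the minimizers in $\mathcal L(\s^2)\cup\mathcal L(\rp^2)$. Suppose that there is $A\in\Pi\setminus V$. Compose a smooth representative $\s^2\to M$ of $A$ with a smooth map $\rp^2\to\s^2$ of degree one modulo $2$. The result lifts to $\widetilde M$ and has class $A$ modulo $2\Pi$. By Lemma \ref{nonempty} it is homotopic to a Lagrangian map, so $\mathcal A_V\neq\emptyset$. Proposition \ref{exist} then gives a minimizer in $\mathcal A_V$, contrary to the definition of $V$. Hence $V=\Pi$, which is the second assertion of the theorem.

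In particular, there is a minimizer if $\Pi\neq2\Pi$. Suppose instead that $\Pi=2\Pi\neq0$. The group $\omega(\Pi)\subset\r$ is contained in $\omega(H_2(M;\z))$, so it is finitely generated. It is also $2$-divisible, so it is zero. Lemma \ref{nonempty} then shows that $\mathcal A_{\{0\}}\neq\emptyset$, and Proposition \ref{exist} again gives a minimizer.

By Theorem \ref{ThSW}(1), a minimizer defined on $\s^2$ is a Hamiltonian stationary Lagrangian sphere. If it is defined on $\rp^2$, then so is its composition with the covering $\s^2\to\rp^2$, because all the conditions in the definition are local.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor1}]
It suffices to show that $\widetilde M$ is contractible if $\pi_2(M)=0$. In that case $H_2(\widetilde M;\z)=0$, so $\widetilde M$ cannot be a closed K\"ahler surface. Hence $\pi_1(M)$ is infinite and $H_4(\widetilde M;\z)=0$. An infinite K\"ahler group has one end \cite{G,ABR}, so $H_3(\widetilde M;\z)=H^1_c(\widetilde M;\z)=0$. The theorems of Hurewicz and Whitehead finish the proof.
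\end{proof}

\subsection{Chern numbers and infinitely many spheres}

We now assume the hypothesis of Theorem \ref{Th2}. Then
\[
\Lambda=\{c_1(A): A\in\Pi,\ \omega(A)=0\}=d\,\z
\]
for some integer $d>0$. For $k\in\Lambda$ we define
\[
a(k)=\inf\{\Area(u): u\in\mathcal L(\s^2),\ c_1(u)=k\}.
\]
This is finite by Lemma \ref{nonempty}, and $a(-k)=a(k)$. Integrating a smooth form that represents $c_1$, we obtain
\begin{equation}\label{lower}
|c_1(u)|\leq C\Area(u),\qquad\text{so that}\qquad |k|\leq C\,a(k).
\end{equation}

A {\it decomposition} of $k\neq0$ is an expression $k=k_1+\dots+k_n$ with all $k_i\in\Lambda\setminus\{0\}$. Its {\it cost} is $\sum a(k_i)$. By \eqref{lower}, only finitely many decompositions have cost below a given bound. Let $K$ be the set of those $k\in\Lambda\setminus\{0\}$ for which every decomposition with $n\geq2$ has cost strictly greater than $a(k)$. Clearly $K=-K$.

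\begin{lemma}\label{attained}
For each $k\in K$ there is a minimizer $u_k\in\mathcal L(\s^2)$ with $c_1(u_k)=k$ and $\Area(u_k)=a(k)$. It has a conical point, it is neither minimal nor a multiple cover, and
\begin{equation}\label{strict}
a(2k)<2a(k).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{AE} there are Lagrangian spheres with Chern number $k$ whose energies tend to $a(k)>0$. Suppose that case (b) of Proposition \ref{split} holds. By \eqref{lower} we may assume that $k'=c_1(v_j)$ and $k''=c_1(w_j)$ do not depend on $j$. They belong to $\Lambda$, and
\[
k'+k''=k,\qquad a(k')\leq a(k)-\eta,\qquad a(k'')\leq\eta\leq a(k)/2 .
\]
The inequalities show that neither $k'$ nor $k''$ equals $k$, so both are non-zero. We have found a decomposition with two terms and cost at most $a(k)$, contrary to $k\in K$. Hence case (a) holds. As in Proposition \ref{exist}, the limit $u_k$ is a minimizer of area $a(k)$.

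Since $k\neq0$, Theorem \ref{ThSW}(2) shows that $u_k$ has a conical point. If its mean curvature vanished, $u_k$ would be a harmonic map of finite energy on a punctured sphere. It would then extend to a branched minimal immersion \cite{SaU}, which has only planar tangent cones. So $u_k$ is not minimal.

Suppose that $u_k=v\circ\phi$ with $\phi:\s^2\to\s^2$ holomorphic of degree $n\geq2$. Then $v\in\mathcal L(\s^2)$ has Chern number $k/n$ and area $a(k)/n$. So $n\,a(k/n)\leq a(k)$, contrary to $k\in K$.

Finally, the map $z\mapsto u_k(z^2)$ has Chern number $2k$ and area $2a(k)$. By Theorem \ref{ThSW}(3) it is not a minimizer, and \eqref{strict} follows.
\end{proof}

\begin{lemma}\label{count}
Let $N(T)$ be the number of positive $k\in K$ with $a(k)\leq T$. Then
\[
3^{\,N(n\,a(d))}\geq 2n+1\qquad\text{for every }n\geq1 .
\]
In particular, $K$ is infinite.
\end{lemma}

\begin{proof}
Let $k=jd$ with $0<|j|\leq n$. Among the decompositions of $k$ of least cost, choose one with the greatest number of terms. Its cost is at most $n\,a(d)$, since $k$ is a sum of $|j|$ copies of $\pm d$.

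Each term $k_i$ belongs to $K$. Otherwise we could decompose $k_i$ further without increasing the cost. The terms are also pairwise different: by \eqref{strict}, replacing two terms equal to $k_i$ with the single term $2k_i$ would lower the cost.

Consequently each of the $2n+1$ numbers $jd$, $|j|\leq n$, can be written as $\sum\epsilon_l\,l$ with $\epsilon_l\in\{-1,0,1\}$. Here $l$ ranges over the positive elements of $K$ with $a(l)\leq n\,a(d)$. There are at most $3^{N(n\,a(d))}$ such sums.
\end{proof}

It remains to distinguish the images of the spheres $u_k$.

\begin{lemma}\label{images}
If $k,l\in K$ are positive and $u_k(\s^2)=u_l(\s^2)$, then $a(k)/k=a(l)/l$.
\end{lemma}

\begin{proof}
Write $u=u_k$ and $v=u_l$. Let $U,U'\subset\s^2$ be the complements of their finite singular sets $S,S'$. Let $W$ be the set of $(x,y)\in U\times U'$ such that $u$ near $x$ and $v$ near $y$ parametrize the same germ of surface.

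The image of $u$ is the union of a finite set and countably many compact embedded discs. By Baire's theorem, one of these discs contains an open piece of $v(U')$. So $W\neq\emptyset$. Locally $W$ is the graph of a conformal or anticonformal map.

We claim that $W$ is closed in $U\times U'$. At a limit point the two germs pass through the same point and have the same tangent plane. In a Weinstein neighbourhood of the first germ, the second is therefore the graph of $dh$, where $h$ is a smooth function on a disc which vanishes on a non-empty open set. Both $h$ and $0$ solve the Hamiltonian stationary equation. This equation is quasilinear of fourth order, and its principal part at $0$ is the square of the Laplacian of the induced metric. In isothermal coordinates we obtain
\[
|\Delta^2h|\leq C\sum_{i=0}^3|D^ih| .
\]
By Protter's unique continuation theorem \cite{P}, a solution of this inequality on a connected domain which vanishes on an open set vanishes identically. This proves the claim.

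After reversing the orientation of the domain of $v$ if necessary, the orientation preserving part $W^+$ of $W$ is a non-empty closed complex curve in $U\times U'$. Its other limit points in $\s^2\times\s^2$ satisfy $u(x)=v(y)$ with $x\in S$ or $y\in S'$. Since $u$ and $v$ are immersions on $U$ and $U'$, such points form a discrete subset of the complement of the finite set $S\times S'$. Applying the Remmert--Stein theorem twice, we see that the closure of $W^+$ is a compact complex curve.

The normalization of one of its components is a closed Riemann surface with non-constant holomorphic maps $\phi,\psi$ to $\s^2$ such that $u\circ\phi=v\circ\psi$. Comparing areas and Chern numbers gives
\[
a(k)\deg\phi=a(l)\deg\psi,\qquad k\deg\phi=l\deg\psi ,
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
Suppose that the spheres $u_k$ have the same image for all $k$ in an infinite set $K_0$ of positive elements of $K$. By Lemma \ref{images} there is $\tau$ such that $a(k)=\tau k$ on $K_0$. Fix $k_0\in K_0$, and write $k\in K_0$ as $k=2qk_0+r$, with $r\in\Lambda$ and $0\leq r<2k_0$. Since $k\in K$,
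\[
\tau k=a(k)\leq q\,a(2k_0)+a(r).
\]
Dividing by $k$ and letting $k\to\infty$ gives $a(2k_0)\geq2\tau k_0=2a(k_0)$. This contradicts \eqref{strict}.

So each image occurs only finitely often. By Lemma \ref{count} there is a sequence $k_j\to\infty$ in $K$ such that the spheres $u_{k_j}$ have pairwise distinct images. They satisfy (1) by Lemma \ref{attained}. They satisfy (3) by \eqref{lower} and Theorem \ref{ThSW}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor2}]
Here $\pi_2(M)=H_2(M;\z)$. In case (1) the kernel of $[\omega]$ is a rational hyperplane on which $c_1$ does not vanish identically, so Theorem \ref{Th2} applies.

In case (2) the K\"ahler classes $[\omega]$ that are not proportional to $c_1$ are dense. Given such a class, choose $\alpha\in H_2(M;\r)$ with $\omega(\alpha)=0$ and $c_1(\alpha)=1$, and a rational class $\alpha'$ close to $\alpha$. Then
\[
[\omega]-\frac{\omega(\alpha')}{c_1(\alpha')}\,c_1
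\]
is a K\"ahler class close to $[\omega]$. It vanishes on $\alpha'$, while $c_1$ does not.
\end{proof}

\section{On the hypotheses and the singular points}

We end with three examples which mark the limits of the results.

First, some topological hypothesis is needed in Corollary \ref{Cor1}. In a flat torus or a compact quotient of the complex hyperbolic plane, an immersed Hamiltonian stationary sphere would be minimal by \eqref{EL}. A manifold of non-positive curvature contains no minimal sphere.

Second, the condition $c_1(A)\neq0$ cannot be removed from Theorem \ref{Th2}. In the product of two unit spheres, the classes with $\omega(A)=0$ are $(k,-k)$. For $k>0$ the calibration $\omega_1-\omega_2$ shows that a sphere $(\phi,\psi)$ in such a class has area at least $8\pi k$. Equality holds exactly when $\phi$ is holomorphic and $\psi$ is antiholomorphic, and it is attained by covers of the graph of the antipodal map, which is Lagrangian. If such a pair is Lagrangian, then $\phi$ and $\psi$ induce the same metric, so they differ by an isometry. Thus every minimizing sphere that is not a multiple cover has area $8\pi$.

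Third, the spheres of Theorem \ref{Th1} cannot always be chosen immersed. The positive $3$-planes in $H^2(M;\r)$ determined by the Ricci-flat metrics on a K3 surface form an open set. So there is a Ricci-flat K\"ahler K3 surface with $\omega(A)\neq0$ for every non-zero $A\in H_2(M;\z)$. In it, every Lagrangian sphere is null-homologous. An immersed Hamiltonian stationary sphere would be minimal by \eqref{EL}, hence special Lagrangian and calibrated, and so not null-homologous. Together with Theorem \ref{Th1} and $b_2(M)=22$, this gives the following conclusion.

\begin{quote}
{\it There is a K3 surface which contains no immersed Hamiltonian stationary Lagrangian sphere, but which contains $22$ singular ones, covering minimizing projective planes whose classes form a basis of $H_2(M;\z_2)$.}
\end{quote}

\end{document}
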